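\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{propn}[theorem]{Proposition}
\newtheorem*{restatepasses}{Theorem~\ref{thm:passes}}
\newtheorem*{restateconn}{Theorem~\ref{thm:conn}}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\err}{err}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cube}[1]{\mathsf{Box}(#1)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\newcommand{\passesstatement}{%
Suppose that a deterministic $p$-pass algorithm with $S$ bits of memory solves a problem on $\{0,\ldots,M\}^m$ for all $(2M+C\log^2 m)$-bounded streams. Then the problem is solved by $p$ adaptively chosen linear sketches, each of size $O(pS\log m\log(mM))$.}
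\newcommand{\connstatement}{%
Any deterministic one-pass algorithm that decides whether an $n$-vertex multigraph is connected requires $\Omega(n^2/\log^3 n)$ bits of memory. This holds even if the stream has length $n^{O(1)}$ and every edge multiplicity lies between $0$ and $O(\log^3 n)$ at all times. The same is true for bipartiteness.}

\begin{document}
\title{Deterministic Streaming in a Box Is Linear Sketching,\\ with Applications to Dynamic Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Deterministic turnstile streaming algorithms are known to be equivalent to linear sketches, provided that they work on streams whose intermediate frequencies are far larger than the final ones. A bound on the intermediate frequencies is called a box constraint. Kallaugher and Price showed that randomized algorithms can use a box constraint to beat linear sketches exponentially.

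We show that for deterministic algorithms the equivalence needs only a box of twice the size of the input, plus a polylogarithmic margin. The proof shows that the collisions of any short summary can be chained so as to follow any line in a subspace of small codimension, without ever straying more than $O(\log^2 m)$ from it in any of the $m$ coordinates. We obtain the following results:
\begin{enumerate}
\item for one pass, an $S$-bit algorithm for a problem on $\{0,\ldots,M\}^m$ that is correct whenever the frequencies stay between $0$ and $2M+O(\log^2 m)$ gives a linear sketch of $O(S\log m\log(mM))$ bits. The problem may be any relation, and the sketch is correct on every input.
\item for $p$ passes, the same box suffices to obtain $p$ adaptively chosen linear sketches.
\item for dynamic graph streams, deciding connectivity or bipartiteness deterministically requires $\Omega(n^2/\log^3 n)$ bits, even when the stream has polynomial length and edge multiplicities never exceed $O(\log^3 n)$. This is optimal up to logarithmic factors. The previous lower bound was $\widetilde\Omega(n^{3/2})$.
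\end{enumerate}
\end{abstract}

\section{Introduction}

Linear sketching is the main tool for processing streams that contain deletions. In the \emph{turnstile model}, a vector $x\in\Z^m$ starts at zero and receives updates $x\leftarrow x\pm e_i$, and an algorithm with little memory must answer a question about the final vector. A linear sketch stores only a few linear functions of $x$, possibly modulo some integers, so a deletion simply cancels the matching insertion.

There is a structural reason why such algorithms dominate the model. Ganguly~\cite{Gan08} showed that a deterministic turnstile algorithm can be replaced by a linear sketch of about the same size. Li, Nguyen, and Woodruff~\cite{LNW14} extended this to randomized algorithms, and Ai, Hu, Li, and Woodruff~\cite{AHLW16} to nonnegative streams and to multiple passes. These reductions run the algorithm on streams whose intermediate frequencies are enormous, even if the final vector lies in $\{0,\ldots,M\}^m$ for a small $M$. They therefore do not apply to an algorithm that is promised that the vector stays in a small box throughout. This promise is known as a \emph{box constraint}. It was identified as a limitation in~\cite{AHLW16}, which handles it when the memory is at most about $(\log M)/m$ bits.

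Kallaugher and Price~\cite{KP20} showed that the limitation is real. They gave problems on which randomized streaming algorithms are exponentially more efficient than linear sketches, both for $0/1$ streams and for streams confined to a box just under twice the size of the input. They also made the deterministic reduction explicit, for streams of length exponential in the memory. Other work has reduced the stream length that the equivalence needs. Hosseini, Lovett, and Yaroslavtsev~\cite{HLY19} handle modular updates, and Jiang, Liu, and Yu~\cite{JLY26} handle integer streams of polynomial length, using polynomially large intermediate frequencies.

To see where large frequencies come from, suppose that inserting a vector $a$ and inserting a vector $a'$ lead to the same memory state. Then the algorithm cannot notice a displacement of $a'-a$. After a suitable prefix such displacements can be repeated at will, so the algorithm cannot notice any vector of the lattice that they generate. The sketch is $x$ modulo this lattice. However, a short lattice vector may be a combination of the generators with huge coefficients, and the stream has to pass through all the partial sums. Reordering the summands with the Steinitz lemma still leaves excursions of size polynomial in $m$. This leads to the question that we study:
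\begin{center}
\emph{Can a deterministic algorithm beat linear sketching when the frequencies always stay small?}
\end{center}

\subsection{Our Results}

Call a stream \emph{$L$-bounded} if its vector lies in $\{0,\ldots,L\}^m$ at all times. Our main theorem gives a negative answer as soon as $L$ exceeds $2M$ by a polylogarithmic amount. Below, $C$ is an absolute constant.

\begin{theorem}\label{thm:main}
Suppose that a deterministic one-pass algorithm with $S$ bits of memory solves a problem on $\{0,\ldots,M\}^m$ for all $(2M+C\log^2 m)$-bounded streams. Then the problem is solved by a linear sketch of size $O(S\log m\log(mM))$.
\end{theorem}

The problem may be a decision, approximation, search, or promise problem. No smoothness is assumed, and the sketch gives a valid answer on every input. The size of the box does not depend on $S$. For Boolean inputs, intermediate frequencies of $O(\log^2 m)$ suffice.

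As in~\cite{Gan08,LNW14,AHLW16}, the sketch is non-uniform, and the algorithm must work for streams of every length. Theorem~\ref{thm:main} does not cover randomized algorithms, or boxes with no margin such as $0/1$ streams.

\paragraph{Multiple Passes.}
The box does not have to grow with the number of passes.

\begin{theorem}\label{thm:passes}
\passesstatement
\end{theorem}

\paragraph{Graph Connectivity.}
In a dynamic graph stream the coordinates are the $m=\binom n2$ pairs of vertices, and $x$ records edge multiplicities. Ahn, Guha, and McGregor~\cite{AGM12} gave randomized algorithms for connectivity and bipartiteness that use $\widetilde O(n)$ bits. A deterministic algorithm that outputs a spanning forest needs $\Omega(n^2)$ bits, because repeatedly deleting its output recovers the graph. That argument does not apply to the decision problem, since one may only delete edges that are known to be present.

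In fact, deciding can be easier. Parter and Tzalik~\cite{PT26}, and independently Khanna, Putterman, and Sudan (see the account in~\cite{YL26}), showed that a simple graph has a deterministic summary of $\widetilde O(n^{7/4})$ bits that determines connectivity after any one batch of valid deletions. They also proved an $\widetilde\Omega(n^{3/2})$ lower bound for such summaries. To our knowledge, this is the best previous lower bound for deciding connectivity deterministically in a dynamic stream. We show that once insertions and deletions are interleaved, one must essentially store the graph.

\begin{theorem}\label{thm:conn}
\connstatement
\end{theorem}

Storing every multiplicity takes $O(n^2\log\log n)$ bits, so the theorem is tight up to logarithmic factors. Here the length and the frequencies are restricted simultaneously. Our streams do use parallel edges, unlike those of~\cite{PT26}, and we do not resolve the case of a graph that is simple at all times.

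\subsection{Our Techniques}

Color each small integer vector by the state that the algorithm reaches after inserting it. A \emph{move} is the difference of two vectors of the same color. Our key lemma gives a subspace $V$ of codimension $O(S\log m)$ in which every line can be followed by a sequence of moves, to within $O(\log^2 m)$ in each coordinate. The proof has three steps.

First we choose $V$. Let $u$ be a Gaussian vector. If the color of $\floor u$ predicts a linear function of $u$ very accurately, we reveal an integer approximation of that function and restrict attention to its kernel. Each such step lowers the conditional entropy of the color by a constant, so there are few steps. The reverse Minkowski theorem~\cite{RS24} lets us keep the integer points of the kernel well spread. In the end, no direction in $V$ can be predicted with very small relative error.

This guarantee is far too weak to be used polynomially many times, so the second step amplifies it. Suppose that a function $g$ is nearly invariant under a random move. Moves are translations, so the derivatives of a smoothed version of $g$ are nearly invariant as well. By the first step, none of these derivatives can be dominated by its linear term along $V$. It follows that each Hermite level of $\nabla_V g$ is small compared with the levels above it. Applying this across $O(\log m)$ levels shows that the correlation of $g$ with a linear function on $V$ is polynomially small.

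The third step is an isoperimetric argument. Let $A$ be the set of points reached so far, and shift a Gaussian measure by a tiny vector $y\in V$. Suppose that one more move adds measure $\beta$ to $A$. By the second step, the shift removes only about $\|y\|\sqrt\beta$. The net loss is therefore $O(\|y\|^2)$, whatever $\beta$ is. A long shift can be cut into polynomially many pieces with negligible total loss, so the reachable set keeps up with the Gaussian.

Several ingredients come from earlier work. Using a terminal strongly connected component of the state graph to repeat moves is the method of~\cite{Gan08,LNW14,AHLW16}. Gaussian noise is also used to expose linear structure in~\cite{JLY26}. The first step combines the entropy decrement argument familiar from correlation rounding~\cite{BRS11} with the determinant minimization behind the canonical filtration of a lattice (see~\cite{RS24}). For Theorem~\ref{thm:conn} we also discard coordinates of high leverage, in the spirit of~\cite{CLM15}.

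\section{Preliminaries}

We write $\|\cdot\|$ for the Euclidean norm and $\cube r=[-r,r]^m$. Two points are \emph{within $r$} of each other if their $\ell_\infty$ distance is at most $r$. The orthogonal projection onto a subspace $V$ is $P_V$, and $\floor u$ is taken coordinatewise. Entropy is measured in nats. We assume that $S,M\ge1$ and that $m$ exceeds a sufficiently large constant, which can be arranged by adding unused coordinates.

\paragraph{Streams and Sketches.}
A \emph{word} is a finite sequence of updates $\pm e_i$. For $a\in\Z^m$, let $W(a)$ be the word of length $\|a\|_1$ that adds $a$ one coordinate at a time. Every coordinate changes monotonically during $W(a)$. A \emph{problem} assigns a nonempty set of valid outputs to each $x\in\{0,\ldots,M\}^m$. If $x$ violates a promise, all outputs are valid.

\begin{definition}
A deterministic $p$-pass algorithm with $S$ bits of memory has disjoint state sets $Q_1,\ldots,Q_p$, each of size at most $2^S$, and a start state in $Q_1$. Each update acts on each $Q_j$ by an arbitrary map. The last state of pass $j$ determines the first state of pass $j+1$, and the last state of pass $p$ determines the output. We write $qw$ for the state reached from $q$ on the word $w$.
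\end{definition}

An algorithm solves a problem for a class of streams if its output is valid on every stream in the class whose sum lies in $\{0,\ldots,M\}^m$.

\begin{definition}
A linear sketch of size $s$ is a homomorphism $\phi$ from $\Z^m$ to an abelian group of order at most $2^s$. It solves a problem if a valid output for $x$ can always be computed from $\phi(x)$. Sketches $\phi_1,\ldots,\phi_p$ are adaptively chosen if $\phi_j$ may depend on $\phi_1(x),\ldots,\phi_{j-1}(x)$. The output is then computed from all $p$ values.
\end{definition}

\paragraph{Lattices.}
Lattices need not have full rank. The determinant and the dual $\Lambda^*$ are taken inside $\spn\Lambda$, and $\det\{0\}=1$. A lattice $\Lambda\subseteq\Z^m$ is \emph{primitive} if $\Lambda=\Z^m\cap\spn\Lambda$. Every sublattice of $\Z^m$ has determinant at least $1$, and only finitely many have determinant below a given bound. If $N$ is a sublattice of $\Lambda^*$, then standard duality gives
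\begin{equation}\label{eq:dual}
\rank(\Lambda\cap N^\perp)=\rank\Lambda-\rank N,\qquad
\det(\Lambda\cap N^\perp)\le\det\Lambda\cdot\det N.
\end{equation}
By Minkowski's second theorem, a lattice $\Lambda$ of rank $d$ contains linearly independent vectors $a_1,\ldots,a_d$ with $\prod_i\|a_i\|\le d^{d/2}\det\Lambda$.

\begin{theorem}[Reverse Minkowski theorem \cite{RS24}]\label{thm:rm}
Let $\Lambda$ be a lattice of rank at most $m$, all of whose sublattices have determinant at least $1$. Then $\sum_{w\in\Lambda}\exp(-\pi t^2\|w\|^2)\le 3/2$ for $t=10(\log_2m+2)$.
\end{theorem}

\paragraph{Gaussians and Polynomials.}
Let $\nabla^kf$ be the tensor of $k$-th partial derivatives of $f$. Its squared norm is the sum of its squared entries over all ordered $k$-tuples. The following facts are standard (see, e.g., \cite[Chapter 11]{OD14}). Equation~\eqref{eq:parseval} is Parseval's identity for the Hermite expansion.

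\begin{propn}\label{prop:gauss}
Let $\xi\sim N(0,t^2I)$, let $f$ be a bounded Borel function, and put $\tilde f(w)=\E f(w+\xi)$. Then $\tilde f$ has bounded derivatives of every order, $\nabla\tilde f(0)=\E[f(\xi)\xi]/t^2$, and
\begin{equation}\label{eq:parseval}
\sum_{k\ge0}\frac{t^{2k}}{k!}\|\nabla^k\tilde f(0)\|^2=\E f(\xi)^2.
\end{equation}
If $f$ itself has bounded derivatives of every order, then $\nabla^k\tilde f(0)=\E\nabla^kf(\xi)$. Every Lipschitz function $f$ satisfies the Poincar\'e inequality $\Var f(\xi)\le t^2\E\|\nabla f(\xi)\|^2$.
\end{propn}

\begin{propn}[Degree two case of Theorem 9.23 of \cite{OD14}]\label{prop:hyper}
If $f$ is a polynomial of degree at most $2$ in independent uniform signs and $\ell\ge2e$, then $\Pr[|f|>\ell(\E f^2)^{1/2}]\le\exp(-\ell/e)$.
\end{propn}

\section{Following a Line with Collisions}\label{sec:line}

We fix the following parameters for the rest of the paper:
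\begin{gather*}
\sigma_0=20(\log_2m+2),\qquad \sigma=10^3\sigma_0,\qquad K=\lceil30\ln m\rceil,\qquad \tau^2=10^7K\sigma^2,\qquad \omega^2=\sigma^2+\tau^2,\\
r=\lceil10\omega\sqrt{\ln m}\rceil=O(\log^2m),\qquad \Gamma=\ln m+2,\qquad \eps=m^{-10},\qquad T=m^5.
\end{gather*}
Throughout, $u\sim N(0,\sigma^2I_m)$, and $\gamma_c$ denotes the measure $N(c,\omega^2I_m)$. The Gaussian tail bound gives
\begin{equation}\label{eq:tail}
\gamma_0(\R^m\setminus\cube{r/2})\le\eps/2,\qquad \Pr[\floor u\notin\cube r]\le\eps/2.
\end{equation}

\begin{definition}
An $S$-bit coloring is a map $\chi$ on $\Z^m$ whose values are at most $2^S$ colors and a special symbol $\bot$, such that $\chi=\bot$ outside $\cube r$ and $\Pr[\chi(\floor u)=\bot]\le\eps$. Its set of \textbf{moves} is
\[
D(\chi)=\{a'-a:\ \chi(a)=\chi(a')\ne\bot\}.
\]
\end{definition}

The set $D(\chi)$ is symmetric, contains $0$, and lies in $\cube{2r}$.

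\subsection{Choosing the Subspace}

\begin{definition}
Let $\chi$ be a coloring and let $\Lambda$ be a primitive lattice. The \textbf{label} of $u$ is the pair $Y=(u+\Lambda,\chi(\floor u))$, where $u+\Lambda\in\R^m/\Lambda$. For a real random variable $F$, let
\[
\err(F)=\big(\E(F-\E[F\mid Y])^2\big)^{1/2}.
\]
We say that $\Lambda$ is \textbf{hidden} from $\chi$ if $\err(\ip vu)\ge\sigma_0\|v\|$ for all $v\in\spn\Lambda$.
\end{definition}

We first find hidden lattices of nearly full rank. The set $Z$ and property~(iii) below are needed only in Section~\ref{sec:conn}.

\begin{lemma}\label{lem:choose}
Let $\chi_1,\ldots,\chi_k$ be $S$-bit colorings and let $0<\kappa\le1$. There are a set $Z\subseteq[m]$ and primitive lattices $\Lambda_1,\ldots,\Lambda_k$, whose vectors vanish on $Z$, such that
\begin{itemize}
\item[(i)] each $\Lambda_t$ is hidden from $\chi_t$,
\item[(ii)] $\frac\kappa2|Z|+\frac1k\sum_t\big(\ln\det\Lambda_t+m-|Z|-\rank\Lambda_t\big)\le2\Gamma S$, and
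\item[(iii)] $\frac1k\sum_t\|P_te_i\|^2\ge1-\kappa$ for every $i\notin Z$, where $P_t$ is the orthogonal projection onto $\spn\Lambda_t$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $h_t(\Lambda)=H(\chi_t(\floor u)\mid u+\Lambda)$. Passing to a sublattice cannot increase $h_t$. Among all sets $Z$ and all primitive lattices vanishing on $Z$, choose those that minimize
\[
\Phi=\frac\kappa2|Z|+\frac1k\sum_{t=1}^k\Big[\ln\det\Lambda_t+(m-|Z|-\rank\Lambda_t)+\Gamma h_t(\Lambda_t)\Big].
\]
All terms are nonnegative and only finitely many lattices have bounded determinant, so the minimum exists. The choice $Z=\emptyset$, $\Lambda_t=\Z^m$ has $\Phi\le\Gamma\ln(2^S+1)\le2\Gamma S$. This proves~(ii).

For (iii), add $i$ to $Z$ and replace each $\Lambda_t$ by $\Lambda_t\cap e_i^\perp$. If $P_te_i=0$, the $t$-th bracket drops by $1$. Otherwise $P_te_i$ is a nonzero vector of $\Lambda_t^*$. By~\eqref{eq:dual}, the middle term is then unchanged, and the bracket drops by at least $-\ln\|P_te_i\|$. In both cases it drops by at least $(1-\|P_te_i\|^2)/2$. The first term of $\Phi$ grows by $\kappa/2$, so minimality gives~(iii).

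It remains to prove (i). Fix $t$, omit it from the notation, and let $V=\spn\Lambda$. We may assume that $V\ne\{0\}$.

\medskip\noindent\emph{The coset alone reveals little.}
Let $N\subseteq\Lambda^*$ be a sublattice of rank $j$. By~\eqref{eq:dual}, replacing $\Lambda$ by $\Lambda\cap N^\perp$ adds at most $\ln\det N+j$ to the bracket. Hence $\det N\ge e^{-j}$. Theorem~\ref{thm:rm} therefore applies to the scaled lattice $e\Lambda^*$, and since $2\pi^2\ge\pi e^2/4$, it gives
\[
\sum_{w\in\Lambda^*\setminus\{0\}}\exp(-2\pi^2\sigma_0^2\|w\|^2)\le\frac12.
\]
By Poisson summation, a Gaussian on $V$ with covariance $\sigma_0^2I$, reduced modulo $\Lambda$, has density between $1/2$ and $3/2$ relative to the uniform distribution.

Write $u=u_\perp+u_1+u_2$ as a sum of independent Gaussians. Here $u_\perp\in V^\perp$, while $u_1,u_2\in V$ have covariances $\sigma_0^2I$ and $(\sigma^2-\sigma_0^2)I$. Put $U=u+\Lambda$. By Bayes' rule, the density of $u_2$ given $U$ is at most three times its unconditional density. Thus for every unit vector $v\in V$ and every $\zeta\in\R$,
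\begin{equation}\label{eq:anti}
\Pr\big[|\ip v{u_2}-\zeta|\le\sigma/50\ \big|\ U\big]\le\frac{3\cdot\sigma/25}{\sqrt{2\pi(\sigma^2-\sigma_0^2)}}\le0.05.
\end{equation}

\medskip\noindent\emph{A predictable direction would lower $\Phi$.}
Suppose that $\err(\ip vu)<\sigma_0$ for some unit vector $v\in V$. Let $B=\chi(\floor u)$ and $f(U,B)=\E[\ip vu\mid U,B]$. Round $10^3\sqrt m\,v$ to a nearest integer vector $b$, and set $X=\ip bu/(10^3\sqrt m)$. Then $\|b\|\le m$ and $P_Vb\neq0$, and $X-\ip vu$ has $L^2$ norm at most $10^{-3}\sigma=\sigma_0$. Consequently both $X-f(U,B)$ and $X-\ip v{u_2}$ have $L^2$ norm at most $2\sigma_0$. By Chebyshev's inequality, each exceeds $\sigma/100$ in absolute value with probability at most $0.04$.

Draw $\tilde B$ from the law of $B$ given $U$, independently of everything else given $U$. Using~\eqref{eq:anti} for the second inequality, we get
\[
\Pr\big[|X-f(U,B)|\le\sigma/100\big]\ge0.96,\qquad
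\Pr\big[|X-f(U,\tilde B)|\le\sigma/100\big]\le0.04+0.05.
\]
The mutual information $I(B;X\mid U)$ is the KL divergence between the laws of $(U,B,X)$ and $(U,\tilde B,X)$. By data processing it is at least $0.96\ln(1/0.09)-\ln2>1$.

Let $\Lambda'=\Lambda\cap b^\perp$. The coset $u+\Lambda'$ determines $U$ and $X$, so $h(\Lambda')\le h(\Lambda)-1$. Applying~\eqref{eq:dual} to the lattice generated by $P_Vb\in\Lambda^*$, we see that the rank drops by one and that $\det\Lambda'\le m\det\Lambda$. Replacing $\Lambda$ by $\Lambda'$ thus adds at most $\ln m+1-\Gamma<0$ to the bracket, which contradicts minimality.
\end{proof}

\subsection{The Effect of a Single Move}

In this subsection $\Lambda$ is hidden from $\chi$ and $V=\spn\Lambda$. Let $u'$ be a conditionally independent copy of $u$ given the label $Y$. Let $z\sim N(0,\tau^2I_m)$ be independent of both, and put
\[
x=u+z,\qquad x'=u'+z.
\]
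The pair $(x,x')$ is exchangeable, and each member has law $\gamma_0$. The difference $x'-x=u'-u$ lies in $\Lambda\subseteq\Z^m$, so it equals $\floor{u'}-\floor u$. It is therefore a move, unless $\chi(\floor u)=\bot$.

The next lemma says that a function that is nearly invariant under this random move has almost no linear part along $V$.

\begin{lemma}\label{lem:amplify}
Let $g:\R^m\to[0,1]$ be a Borel function, and let $\mathcal E=\E(g(x)-g(x'))^2$. Then
\[
\frac1{\omega^2}\big\|P_V\E[g(x)x]\big\|\le\sqrt{2\mathcal E}+m^{-10}.
\]
\end{lemma}

\begin{proof}
Let $G(w)=\E g(w+z)$, write $\nabla_V=P_V\nabla$, and define
\[
A_k=\big\|\E\nabla^k\nabla_VG(u)\big\|^2,\qquad \alpha_k=\frac{\tau^{2k}}{k!}A_k\qquad(k\ge0).
\]
By Proposition~\ref{prop:gauss}, the quantity to be bounded is $\sqrt{\alpha_0}$. Applying~\eqref{eq:parseval} to $g$ with $t=\omega$ gives $A_k\le(k+1)!/\omega^{2k+2}$, and so
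\begin{equation}\label{eq:apriori}
\alpha_k\le k+1.
\end{equation}

We first check that the derivatives of $G$ are nearly determined by the label. Fix $u$ and $u'$, and apply~\eqref{eq:parseval} with $t=\tau$ to the function $z\mapsto g(u+z)-g(u'+z)$. Keeping only the $k$-th term and averaging over $(u,u')$ gives
\[
\E\|\nabla^kG(u)-\nabla^kG(u')\|^2\le k!\,\tau^{-2k}\mathcal E.
\]
We have $\err(F(u))^2=\frac12\E(F(u)-F(u'))^2$ for every bounded $F$. Hence
\begin{equation}\label{eq:inherit}
2\sum_{I\in[m]^k}\err(\partial_IG(u))^2\le k!\,\tau^{-2k}\mathcal E.
\end{equation}

Next we use that $\Lambda$ is hidden. Let $F=\partial_IG$, let $v=\E\nabla_VF(u)\in V$, and let $u_\perp=u-P_Vu$. Define $R$ by
\[
F(u)=\E[F(u)\mid u_\perp]+\ip vu+R(u).
\]
Given $u_\perp$, the remainder $R(u)$ has mean zero, and $\nabla_VR=\nabla_VF-v$. The Poincar\'e inequality on $V$ gives $\E R(u)^2\le\sigma^2\E\|\nabla_VF(u)-v\|^2$. Now $\err$ is a seminorm bounded by the $L^2$ norm. It vanishes on functions of $u_\perp$, because the coset $u+\Lambda$ determines $u_\perp$. Therefore
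\[
\sigma_0^2\|v\|^2\le\err(\ip vu)^2\le2\err(F(u))^2+2\sigma^2\E\|\nabla_VF(u)-v\|^2.
\]
The last expectation is the sum of the variances of the entries of $\nabla_VF(u)$. Expand these by~\eqref{eq:parseval} with $t=\sigma$, sum over $I\in[m]^k$, and use~\eqref{eq:inherit}. This yields
\[
\sigma_0^2A_k\le k!\,\tau^{-2k}\mathcal E+2\sigma^2\sum_{i\ge1}\frac{\sigma^{2i}}{i!}A_{k+i}.
\]
Multiplying by $\tau^{2k}/(k!\,\sigma_0^2)$ and using $\sigma_0\ge1$, we obtain
\begin{equation}\label{eq:recursion}
\alpha_k\le\mathcal E+2\cdot10^6\sum_{i\ge1}\binom{k+i}i\Big(\frac1{10^7K}\Big)^i\alpha_{k+i}.
\end{equation}

Let $\mu=\sup_k2^{-k}\alpha_k$, which is finite by~\eqref{eq:apriori}. If $k<K$, then $\binom{k+i}i\le(k+1)^i\le K^i$, and~\eqref{eq:recursion} gives
\[
2^{-k}\alpha_k\le\mathcal E+2\cdot10^6\,\mu\sum_{i\ge1}(2\cdot10^{-7})^i\le\mathcal E+\mu/2.
\]
If $k\ge K$, then~\eqref{eq:apriori} gives $2^{-k}\alpha_k\le(K+1)2^{-K}\le m^{-20}$. Thus $\mu\le\max(\mathcal E+\mu/2,m^{-20})$, and so $\alpha_0\le\mu\le2\mathcal E+m^{-20}$.
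\end{proof}

We can now show that one move compensates for a small shift of the Gaussian along $V$, essentially up to a second-order loss.

\begin{lemma}\label{lem:step}
Let $A\subseteq\R^m$ be a Borel set, and let $A^+=A+(D(\chi)\cap\Lambda)$. For every $c\in\R^m$ and every $y\in V$ with $\|y\|\le1$,
\[
\gamma_{c+y}(A^+)\ge\gamma_c(A)-5\|y\|^2-3m^{-5}\|y\|.
\]
\end{lemma}

\begin{proof}
By translating $A$, we may assume that $c=0$. Note that $A\subseteq A^+$. Let $\beta=\gamma_0(A^+\setminus A)$, and let $g$ be the indicator of $A$. If $x\in A$ and $x'\notin A$, then either $x'\in A^+\setminus A$ or $\chi(\floor u)=\bot$. By exchangeability, $\mathcal E\le2\beta+2\eps$. Lemma~\ref{lem:amplify} now gives
\[
\big|\E[g(x)\ip yx]\big|/\omega^2\le\|y\|\,(2\sqrt\beta+3m^{-5}).
\]
Write the density of $\gamma_y$ relative to $\gamma_0$ as $\rho(x)=1+\ip yx/\omega^2+\rho_2(x)$, and let $a=\|y\|^2/\omega^2\le\|y\|^2\le 1$. Direct computation gives
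\[
\E(\rho(x)-1)^2=e^a-1\le2a,\qquad \E\rho_2(x)^2=e^a-1-a\le a^2.
\]
By Cauchy--Schwarz,
\[
\gamma_y(A)\ge\gamma_0(A)-\|y\|(2\sqrt\beta+3m^{-5})-\|y\|^2,\qquad
\gamma_y(A^+\setminus A)\ge\beta-2\|y\|\sqrt\beta.
\]
Add these two inequalities and use $\beta-4\|y\|\sqrt\beta\ge-4\|y\|^2$.
\end{proof}

\subsection{Chaining the Moves}

The following is our key lemma. It allows the coloring to change at every step.

\begin{lemma}\label{lem:walk}
For $t=1,\ldots,T$, let $\Lambda_t$ be hidden from a coloring $\chi_t$, and let $y_t\in\spn\Lambda_t$ satisfy $\|y_t\|\le m^{-3}$. Then there are moves $\delta_t\in D(\chi_t)\cap\Lambda_t$ such that
\[
\Big\|\sum_{i\le t}\delta_i-\sum_{i\le t}y_i\Big\|_\infty\le r\qquad\text{for all }t\le T.
\]
\end{lemma}

\begin{proof}
Let $c_t=\sum_{i\le t}y_i$. Define $A_0=\cube{r/2}$ and
\[
A_t=\big(A_{t-1}+(D(\chi_t)\cap\Lambda_t)\big)\cap\big(c_t+\cube{r/2}\big).
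\]
By Lemma~\ref{lem:step} and~\eqref{eq:tail},
\[
\gamma_{c_t}(A_t)\ge\gamma_{c_{t-1}}(A_{t-1})-5m^{-6}-3m^{-8}-\eps.
\]
Since $\gamma_0(A_0)\ge1-\eps$ and $T=m^5$, we get $\gamma_{c_T}(A_T)\ge1-O(1/m)>0$. Pick a point $a_T\in A_T$ and trace it back to points $a_t\in A_t$ with $\delta_t:=a_t-a_{t-1}\in D(\chi_t)\cap\Lambda_t$. Then $\sum_{i\le t}\delta_i-c_t=(a_t-c_t)-a_0\in\cube r$.
\end{proof}

\section{From Streaming Algorithms to Linear Sketches}

Lemma~\ref{lem:walk} reaches its target only approximately. When a single coloring can be reused without limit, the error can be removed for all targets in the kernel of a small sketch.

\begin{lemma}\label{lem:exact}
Let $\chi$ be an $S$-bit coloring that does not take the value $\bot$ in $\cube r$. There is a linear sketch $\phi$ of size $O(S\log m\log(mM))$ with the following property. For every $\lambda\in\Z^m\cap\cube M$ with $\phi(\lambda)=0$, some sequence of moves leads from $0$ to $\lambda$ and stays within $7r$ of the segment $[0,\lambda]$.
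\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:choose} with $k=1$ and $\kappa=1$. It gives a lattice $\Lambda$ hidden from $\chi$ for which $d:=m-\rank\Lambda$ and $\ln\det\Lambda$ are both $O(S\log m)$. Let $V=\spn\Lambda$. In this proof a \emph{walk} is a sequence of points whose steps lie in $D(\chi)\cap\Lambda$. Let $\Lambda_0\subseteq\Lambda$ be the group generated by these steps.

\medskip\noindent\emph{Tracking a path.}
Let $v_0=0,v_1,\ldots,v_N$ be points of $V$, each within $r$ of the previous one. We claim that there is a walk through points $h_0=0,h_1,\ldots,h_N$ such that $h_i$ is within $r$ of $v_i$, and the part from $h_i$ to $h_{i+1}$ stays within $2r$ of $v_i$. Given $h_i$, apply Lemma~\ref{lem:walk} with $\chi_t=\chi$, $\Lambda_t=\Lambda$, and $y_t=(v_{i+1}-h_i)/T$. This is allowed because $\|y_t\|\le2r\sqrt m/T\le m^{-3}$. Started at $h_i$, the resulting walk ends within $r$ of $v_{i+1}$ and stays within $r$ of the segment $[h_i,v_{i+1}]$. That segment is within $r$ of $v_i$, which proves the claim.

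\medskip\noindent\emph{Short vectors have walks in a small box.}
Let $\lambda\in\Lambda_0\cap\cube r$. Let $R$ be the least integer such that $\cube R$ contains a walk $p_0=0,p_1,\ldots,p_N=\lambda$. We show that $R\le6r$. Moves lie in $\cube{2r}$, so we can track the points $v_i=-p_i/2$. The tracking walk lies in $\cube{R/2+2r}$.

Now interleave the two walks. From $p_i+h_i$, use the steps of the tracking walk to reach $p_i+h_{i+1}$, and then take one step to $p_{i+1}+h_{i+1}$. Every point visited is within $2r$ of some $p_i/2$, and the last is $\lambda+h_N$. From there, run the tracking walk backwards to reach $\lambda$. The whole walk lies in $\cube{R/2+3r}$. By minimality $R\le R/2+3r$, so $R\le6r$.

For an arbitrary $\lambda\in\Lambda_0$, track the segment $[0,\lambda]$ to a point $h\in\Lambda_0$ within $r$ of $\lambda$. Then append a walk of the above kind for $\lambda-h$. The result stays within $7r$ of the segment.

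\medskip\noindent\emph{The sketch.}
By tracking, every point of $\Lambda$ is within $r$ of $\Lambda_0$. So every coset of $\Lambda_0$ in $\Lambda$ has a representative in $\cube r$. Two representatives of the same color differ by an element of $D(\chi)\cap\Lambda$ and hence lie in the same coset. Therefore $|\Lambda/\Lambda_0|\le2^S$.

Since $\Lambda$ is primitive, it is a direct summand of $\Z^m$. Fix a homomorphism $\pi:\Z^m\to\Lambda$ that is the identity on $\Lambda$. By~\eqref{eq:dual} applied to $\Z^m$, the lattice $\Z^m\cap V^\perp$ has rank $d$ and determinant at most $\det\Lambda$. It therefore contains linearly independent vectors $a_1,\ldots,a_d$ with $\prod_i\|a_i\|\le m^{d/2}\det\Lambda$. Put $n_i=M\|a_i\|_1+1\le2M\sqrt m\|a_i\|$, and define
\[
\phi(x)=\big(\pi(x)\bmod\Lambda_0,\ \ip{a_1}x\bmod n_1,\ \ldots,\ \ip{a_d}x\bmod n_d\big).
\]
The target group has order at most $2^S(2mM)^d\det\Lambda$, which gives the stated size. Suppose that $\lambda\in\Z^m\cap\cube M$ and $\phi(\lambda)=0$. Since $|\ip{a_i}\lambda|<n_i$, all of these inner products vanish. Hence $\lambda\in\Z^m\cap V=\Lambda$, and then $\lambda=\pi(\lambda)\in\Lambda_0$.
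\end{proof}

We now prove Theorem~\ref{thm:passes}. Theorem~\ref{thm:main} is the case $p=1$.

\begin{restatepasses}
\passesstatement
\end{restatepasses}

\begin{proof}
Let $c=M+10r$, and choose $C$ so that $20r\le C\log^2m$. We will use only the correctness of the algorithm on $2c$-bounded streams.

Let $\mathcal W$ be the set of words with sum zero and with all prefix sums in $\cube r$. It is closed under concatenation. Each such word induces a map on the finite set $Q_1\cup\cdots\cup Q_p$. Form a directed graph on these maps, with an arc for appending any word of $\mathcal W$. Choose $w_*\in\mathcal W$ whose map lies in a terminal strongly connected component. Then for every $w\in\mathcal W$ there is a word $\bar w\in\mathcal W$ such that
\begin{equation}\label{eq:return}
q\,w_*\,w\,\bar w=q\,w_*\qquad\text{for all states }q.
\end{equation}

Let $x$ be the input, and let $q_1$ be the start state. We describe round $j$, assuming that the earlier answers have determined states $q_1,\ldots,q_j$ with $q_i\in Q_i$. Put $\hat q_i=q_i\,W(c\one)\,w_*$, and color each integer point $a\in\cube r$ by
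\[
\chi_j(a)=\big(\hat q_1W(a),\ldots,\hat q_jW(a)\big).
\]
With $\bot$ outside the box, this is a $jS$-bit coloring by~\eqref{eq:tail}. Let $\phi_j$ be the sketch given by Lemma~\ref{lem:exact}.

Suppose that $\chi_j(a)=\chi_j(a')\neq\bot$, and let $w=W(a)W(-a)\in\mathcal W$. By~\eqref{eq:return}, the word $W(a')W(-a)\bar w$ fixes each of $\hat q_1,\ldots,\hat q_j$. Its sum is $a'-a$, and its prefix sums lie in $\cube{3r}$. Concatenating such words along the moves of Lemma~\ref{lem:exact}, we obtain a word $L_j(\lambda)$ for each $\lambda\in\ker\phi_j\cap\cube M$. This word has sum $\lambda$, fixes $\hat q_1,\ldots,\hat q_j$, and has all prefix sums within $10r$ of $[0,\lambda]$.

After receiving $\phi_j(x)$, let $x_j$ be the lexicographically first vector of $\{0,\ldots,M\}^m$ that agrees with $x$ under $\phi_1,\ldots,\phi_j$. For $i<j$, the difference $x_{i+1}-x_i$ lies in $\ker\phi_i\cap\cube M$. We may therefore define
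\begin{equation}\label{eq:stream}
w_j=W(c\one)\;w_*\;L_{j-1}(x_j-x_{j-1})\cdots L_1(x_2-x_1)\;W(x_1-c\one).
\end{equation}
This word has sum $x_j$ and depends only on the first $j$ answers. If $j<p$, let $q_{j+1}$ be the state in which pass $j+1$ starts when pass $j$ ends in $q_jw_j$. If $j=p$, return the output associated with the state $q_pw_p$.

To prove correctness, put $x_{p+1}=x$ and define $w_{p+1}$ by~\eqref{eq:stream}. For $i\ge j$, the words $L_i(\cdot)$ fix $\hat q_j$. Hence $q_jw_{p+1}=q_jw_j$ for all $j\le p$. By induction, pass $j$ of the algorithm on the stream $w_{p+1}$ starts in $q_j$. So we return exactly the output of the algorithm on $w_{p+1}$, a stream with sum $x$.

It remains to check that $w_{p+1}$ is $2c$-bounded. This is clear during $W(c\one)w_*$. The word $L_i(x_{i+1}-x_i)$ takes the vector from $c\one+x-x_{i+1}$ to $c\one+x-x_i$. Both points are within $M$ of $c\one$, so the vector stays within $M+10r=c$ of $c\one$. The last word moves each coordinate monotonically between two values in $[0,2c]$.
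\end{proof}

\section{Application to Graph Connectivity}\label{sec:conn}

On a stream of polynomial length, an algorithm can keep a clock and never revisit a state. We therefore cannot use~\eqref{eq:return}. The next lemma replaces it by a short way of bringing different executions together at a later state.

\begin{lemma}\label{lem:checkpoint}
Consider a one-pass algorithm with $S\le m$ bits of memory. For every state $q$, there are a state $q'$ and an $S$-bit coloring $\chi$ with the following property. For each $\delta\in D(\chi)$, some word of length $m^{O(1)}$ takes $q$ to $q'$, has sum $\delta$, and has all prefix sums in $\cube{3r}$.
\end{lemma}

\begin{proof}
Let $\nu$ be the law of $\floor u$ conditioned on lying in $\cube r$. Call $X(a)=W(a)W(-a)$, for $a$ in the support of $\nu$, an \emph{excursion}. Let $J=\lceil2S/\eps\rceil$, and let $q'$ be the most likely state after $J$ independent excursions from $q$, each drawn from $\nu$. Let $p_j(v)$ be the probability that $j$ such excursions take the state $v$ to $q'$. Then $p_J(q)\ge2^{-S}$.

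Set $v_J=q$. For $j=J,\ldots,1$, let $v_{j-1}$ be a state of the form $v_jX(a)$ that maximizes $p_{j-1}$. Say that $a$ is \emph{dead at step $j$} if $p_{j-1}(v_jX(a))=0$. If the dead vectors have $\nu$-measure more than $\eps/2$, then $p_{j-1}(v_{j-1})\ge p_j(v_j)/(1-\eps/2)$. This cannot happen at every step, since otherwise $p_0(v_0)\ge2^{-S}e^{\eps J/2}>1$.

Fix a step $j$ at which the dead vectors have measure at most $\eps/2$. Define $\chi(a)=v_jW(a)$ if $a\in\cube r$ is not dead, and $\chi(a)=\bot$ otherwise. By~\eqref{eq:tail}, this is an $S$-bit coloring.

Suppose that $\chi(a)=\chi(a')\ne\bot$. Go from $q$ to $v_j$ by $J-j$ excursions. Apply $W(a')W(-a)$, which leads to the state $v_jX(a)$. Since $a$ is not dead, some $j-1$ further excursions lead to $q'$. The whole word has sum $a'-a$, length at most $2rmJ$, and prefix sums in $\cube{3r}$.
\end{proof}

To fool a connectivity algorithm, we steer the unnoticed displacement so that it adds edges across a random cut and removes edges inside its two sides.

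\begin{restateconn}
\connstatement
\end{restateconn}

\begin{proof}
Let $m=\binom n2$, and suppose that the algorithm uses $S\le m$ bits. Put
\[
\ell=20\ln m,\qquad \kappa=\frac1{4\ell^2},\qquad c=\lceil4r\ell\rceil+4r=O(\log^3n).
\]
Let $q_0$ be the state after the word $W(c\one)$. Applying Lemma~\ref{lem:checkpoint} repeatedly gives states $q_1,\ldots,q_T$ and colorings $\chi_1,\ldots,\chi_T$, where every move of $\chi_t$ is realized by a word from $q_{t-1}$ to $q_t$. Apply Lemma~\ref{lem:choose} to these colorings to obtain $Z$, $\Lambda_t$, and $P_t$. By part~(ii),
\[
|Z|\le4\Gamma S/\kappa=O(S\log^3n).
\]
It therefore suffices to show that the algorithm makes an error if $|Z|<m/3$.

\medskip\noindent\emph{The displacement.}
Give the vertices independent uniform signs $\xi_1,\ldots,\xi_n$. For a pair $i=\{v,w\}$, let $s_i=-\xi_v\xi_w$. Thus $s_i=1$ exactly when $i$ crosses the cut defined by $\xi$. The $s_i$ are orthonormal polynomials of degree two in $\xi$.

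Let $\bar P_t=\frac1T\sum_{j\le t}P_j$, so that $0\preceq\bar P_t\preceq I$. For all $i$ and $t$, we have $\E(\bar P_ts)_i^2=\|\bar P_te_i\|^2\le1$. For $i\notin Z$, part~(iii) of Lemma~\ref{lem:choose} gives
\[
\E(s-\bar P_Ts)_i^2=\|(I-\bar P_T)e_i\|^2\le\ip{e_i}{(I-\bar P_T)e_i}\le\kappa.
\]
Apply Proposition~\ref{prop:hyper} to these polynomials. There are at most $2m^6$ of them, and each fails with probability at most $e^{-\ell/e}\le m^{-7}$. So with probability $1-o(1)$,
\begin{equation}\label{eq:goodcut}
\|\bar P_ts\|_\infty\le\ell\quad\text{for all }t,\qquad |(\bar P_Ts)_i-s_i|\le\tfrac12\quad\text{for all }i\notin Z.
\end{equation}

For any cut satisfying~\eqref{eq:goodcut}, apply Lemma~\ref{lem:walk} with $y_t=4rP_ts/T$. This is allowed because $\|y_t\|\le4r\sqrt m/T\le m^{-3}$. We obtain moves $\delta_t\in D(\chi_t)\cap\Lambda_t$ whose partial sums lie in $\cube{4r\ell+r}$. Their total $\Delta$ is within $r$ of $4r\bar P_Ts$. Hence
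\begin{equation}\label{eq:signs}
\Delta_i=0\quad\text{for }i\in Z,\qquad s_i\Delta_i\ge r>0\quad\text{for }i\notin Z.
\end{equation}
Write $\Delta=\Delta^+-\Delta^-$ for the decomposition into positive and negative parts, and view both parts as multigraphs. By~\eqref{eq:signs}, the support of $\Delta^+$ is the set of crossing pairs outside $Z$. The support of $\Delta^-$ is the set of non-crossing pairs outside $Z$.

\medskip\noindent\emph{Two streams with the same final state.}
Let $F$ be a simple graph, to be chosen below. Both streams begin with $W(c\one)$. For $t=1,\ldots,T$, the first stream goes from $q_{t-1}$ to $q_t$ using the move $0$, and the second does so using the move $\delta_t$. Both end with $W(F+\Delta^--c\one)$. They reach the same state, and their final multigraphs are
\[
G_0=F+\Delta^-\qquad\text{and}\qquad G_1=G_0+\Delta=F+\Delta^+.
\]
Both streams have length $n^{O(1)}$. Between the first and last words, the vector stays within $4r\ell+r+3r\le c$ of $c\one$. The first and last words move each coordinate monotonically between two values in $[0,2c]$. So both streams are $2c$-bounded.

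\medskip\noindent\emph{Connectivity.}
Fix a pair outside $Z$. It crosses the cut with probability $1/2$, so some cut satisfies~\eqref{eq:goodcut} and separates this pair. Let $F$ consist of a spanning tree on each side of the cut. Then $G_0$ is disconnected and $G_1$ is connected, so the algorithm errs on one of the two streams.

\medskip\noindent\emph{Bipartiteness.}
More than $2m/3>n^2/4$ pairs lie outside $Z$, so by Mantel's theorem three of them form a triangle. Its vertices receive the same sign with probability $1/4$. Choose a cut for which this happens and~\eqref{eq:goodcut} holds, and let $F$ be empty. Then $G_0$ contains a triangle and $G_1$ is bipartite, so again the algorithm errs.
\end{proof}

\end{document}
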